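\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{{\mathcal A}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Hi}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\out}{{\rm out}}
\newcommand{\inn}{{\rm in}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Collision Theory for Massless Wigner Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct incoming and outgoing multi-particle states, and hence a Poincar\'e invariant scattering matrix, for the massless particles of any local theory with observables in spacelike cones, in every spacetime dimension $d\ge3$. This covers two cases outside the existing collision theory, which rests on Huygens' principle: particles with continuous spin, and massless particles in odd dimension. The construction uses von Neumann algebras attached to open subsets of the celestial sphere. The vacuum is an exact product state on these algebras, and the massless one-particle states are precisely their additive vectors. When observables exist in bounded regions, we also obtain asymptotic Weyl operators on the whole Hilbert space. In an asymptotically complete theory with the Bisognano-Wichmann property, the modular conjugation of a wedge is the free one multiplied by the scattering matrix.
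\end{abstract}
\maketitle

\section{Introduction}

In Wigner's description a particle is an irreducible representation of the Poincar\'e group. In an interacting theory one asks for more: it should be possible to prepare several particles independently in the remote past, and to recognize them in the remote future. Three pieces of structure are involved:
\begin{enumerate}
\item The representation on the one-particle space.
\item The free theory on the Fock space over it.
\item The wave operators, which embed this Fock space in the Hilbert space of the interacting theory.
\end{enumerate}

The first two are well understood. Brunetti, Guido and Longo \cite{BGL} showed that modular localization attaches a free net to every positive energy representation of the proper Poincar\'e group, and that the vacuum is cyclic for the algebras of spacelike cones. Their construction includes continuous spin. In that case there are string-localized fields \cite{MSY}, but no Wightman fields \cite{Y} and no states localized in bounded regions \cite{LMR}.

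The third is less complete. For isolated massive shells one has Haag-Ruelle theory \cite{Haag}, which Buchholz and Fredenhagen extended to operators localized in spacelike cones \cite{BF}. For massless particles the theory is due to Buchholz \cite{Bu1,Bu3}; see \cite{AD,DH} for simplifications and \cite{DM} for an application to modular theory. It relies on Huygens' principle and on the presence of observables inside a forward light cone, and it is formulated in even dimension.

Two classes of particles are thereby left out. One consists of the massless particles in odd dimension, where Huygens' principle fails. These include the Goldstone bosons of three-dimensional models, a setting in which continuous symmetry breaking has been proved \cite{FSS}. The other consists of the massless particles that can only be localized in spacelike cones, in particular those with continuous spin. Scattering amplitudes have been proposed for the latter \cite{ST}. To our knowledge, collision states have not been derived from the general principles of quantum field theory for either class.

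The purpose of this paper is to construct the wave operators for all massless particles at once. We assume a Poincar\'e covariant local net on spacelike cones in dimension $d\ge3$, with positive energy, a unique vacuum and the Reeh-Schlieder property. Let $\Hi_1$ be the massless one-particle space. We obtain canonical isometries
\[
V^{\out},\,V^{\inn}:\Gamma(\Hi_1)\longrightarrow\Hi
\]
from the Fock space to the physical Hilbert space, intertwining the Poincar\'e actions (Theorem \ref{main}). Nothing is assumed about the helicities, the multiplicities or the rest of the spectrum.

The usual approach controls products of time dependent operators, using cluster estimates or energy bounds. We work with algebras instead. To an open subset $\Theta$ of the celestial sphere we attach the von Neumann algebra $\N(\Theta)$ of observables that are localized, at arbitrarily late times, along the light rays with direction in $\Theta$. The algebras of disjoint sets commute and are translation invariant. By positivity of the energy, the vacuum $\Omega$ is then a product state on them. A massless one-particle vector with momenta directed in $\Theta$ lies in the closure of $\N(\Theta)\Omega$, and to prove this one only has to approximate vectors, with no control of operator norms. Collision states are then tensor products. Conversely, the algebras $\N(\Theta)$ determine $\Hi_1$ (Theorem \ref{converse}).

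If the vacuum is cyclic for a double cone algebra, we prove moreover that the asymptotic Weyl operators exist as strong limits on all of $\Hi$, in even and odd dimension alike (Theorem \ref{fields}). We do not know whether this last statement holds for nets localized only in cones. We make no claim about asymptotic completeness, nor about the existence of interacting models with continuous spin.

Several ingredients have antecedents. The factorization argument is the one used by Driessler for algebras on a null plane \cite{Dr}, and the resulting picture resembles Buchholz's theory of waves in two dimensions \cite{Bu2}. Spherical means with time averaging come from \cite{Bu3}. Lemma \ref{decr} is close to the construction of polarization-free generators in \cite{BBS}. Section \ref{sec:fields} uses a central limit argument of the kind developed for fluctuation operators in \cite{GVV}.

\section{Basic Preliminaries}

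We work on the Minkowski spacetime $\R^d$, $d\geq 3$, with $x\cdot y=x^0y^0-\vec x\cdot\vec y$ and $x^2=x\cdot x$. The Euclidean norm is denoted by $|x|$, and $\cV_\pm$ are the open light cones. We put $k=d-2$. The celestial sphere $\Sp$ is the unit sphere of $\R^{d-1}$, of dimension $k$. For $n\in\Sp$ we set $\ell_n=(1,n)$. The Lorentz group acts on $\Sp$ by $\Lambda\ell_n\in\R_+\ell_{\Lambda n}$.

By a \emph{region} we mean an open double cone or a spacelike cone. The latter is a set $a+\bigcup_{\lambda>0}\lambda\cO$, where $\cO$ is a double cone whose closure is spacelike to the origin. A \emph{net} assigns to each region $D$ a von Neumann algebra $\A(D)$ on a Hilbert space $\Hi$, subject to the following conditions.
\begin{itemize}
\item[{\bf (a)}] {\bf Isotony and locality.} $\A(D_1)\subset\A(D_2)$ if $D_1\subset D_2$, and the two algebras commute if the regions are spacelike separated.
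\item[{\bf (b)}] {\bf Covariance.} There is a strongly continuous unitary representation $U$ of ${\mathcal P}_+^\uparrow$ such that $\alpha_g={\rm Ad}\,U(g)$ maps $\A(D)$ onto $\A(gD)$.
\item[{\bf (c)}] {\bf Positivity of the energy.} The translations $U(x)=e^{iP\cdot x}$ have spectrum in $\overline{\cV_+}$. Their fixed vectors are the multiples of a $U$-invariant unit vector $\Omega$.
\item[{\bf (d)}] {\bf Reeh-Schlieder property.} $\Omega$ is cyclic for the algebra of every spacelike cone.
\end{itemize}
The double cone algebras are allowed to be trivial, so the free nets of \cite{BGL} with a unique vacuum are included. We call the net \emph{locally generated} if $\Omega$ is cyclic for some double cone algebra. A Haag-Kastler net with the Reeh-Schlieder property is of this kind, once it is extended to cones by additivity.

For an open set $R$, let $\A(R)$ be generated by the algebras of the regions contained in $R$. Scalar products are linear in the second variable, and $\omega=\langle\Omega,\cdot\,\Omega\rangle$.

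For a Borel set $\Theta\subset\Sp$, let $E(\Theta)$ be the spectral projection of $P$ for the set $\{\lambda\ell_n:\lambda>0,\ n\in\Theta\}$, and let $\Hi_1(\Theta)$ be its range. The massless one-particle space is $\Hi_1=\Hi_1(\Sp)$. We write $U_1$ for the restriction of $U$ to it.

\begin{Lemma}\label{ac}
$E(\Theta)=0$ if $\Theta$ has Lebesgue measure zero.
\end{Lemma}
\begin{proof}
For $\xi\in\Hi$, the function $r\mapsto\|E(\Theta)U(r)\xi\|^2=\langle\xi,E(r^{-1}\Theta)\xi\rangle$ is continuous on the rotation group. Its Haar integral vanishes by Fubini's theorem, so it vanishes at $r=1$.
\end{proof}

We fix a sequence $(\Pi_N)$ of finite families of disjoint open proper subsets of $\Sp$, called cells. We require that each family cover $\Sp$ up to a null set, that each cell of $\Pi_{N+1}$ lie in a cell of $\Pi_N$, and that the maximal diameter tend to zero. One may take the radial projection of the dyadic subdivisions of the faces of a cube. By Lemma \ref{ac}, $\Hi_1=\bigoplus_{\Theta\in\Pi_N}\Hi_1(\Theta)$.

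Finally, $\Gamma(\Hi_1)$ denotes the Bose Fock space, with vacuum $\Omega_0$. We put $\Phi(\psi)=a^*(\psi)+a(\psi)$ and $w(\psi)=e^{i\Phi(\psi)}$, so that
\begin{equation}\label{weyl}
w(\psi)w(\chi)=e^{-i\im\langle\psi,\chi\rangle}w(\psi+\chi),\qquad
\langle\Omega_0,w(\psi)\Omega_0\rangle=e^{-\|\psi\|^2/2}.
\end{equation}

\section{Radiation algebras}

Let $z\ne0$ with $z^2\le0$. Its \emph{shadow} is
\[
\sigma(z)=\{n\in\Sp: z\cdot\ell_n\le0\}.
\]
These are the directions in which light emitted at $z$ reaches null infinity no later than light emitted at the origin. The shadow is the closed cap with center $\vec z/|\vec z|$ and angular radius $\arccos(z^0/|\vec z|)$. It depends continuously on $z$, and $\sigma(\Lambda z)=\Lambda\sigma(z)$.

Throughout, $K$ and $K'$ denote compact proper subsets of $\Sp$. We define
\begin{align*}
Z(K)&=\{z\neq0: z^2\le0,\ \sigma(z)\subset K\},\\
R_T(K,\rho)&=\{z+y: z\in Z(K),\ |z|>T,\ |y|<\rho\}\qquad(\rho,T>0).
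\end{align*}
The set $Z(K)$ is a cone, closed in $\R^d\setminus\{0\}$. Its lightlike elements are the positive multiples of the vectors $\ell_n$, $n\in K$. If $K$ has non-empty interior, then $Z(K)$ contains a spacelike cone with apex at the origin. We also put
\[
K^*=\{v\in\R^d: v\cdot\ell_n\ge0\ \text{for all } n\in K\}\supset\overline{\cV_+}.
\]

\begin{Lemma}\label{geo}
Let $\rho>0$.
\begin{itemize}
\item[$(i)$] If $K\cap K'=\emptyset$, then $R_T(K,\rho)$ and $R_T(K',\rho)$ are spacelike separated for large $T$.
\item[$(ii)$] Given $K$, there is a spacelike cone $C_0$ with the following property: for each $v\in K^*$, it is spacelike to $R_T(K,\rho)-v$ for large $T$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $K\cap K'=\emptyset$, $z\in Z(K)$ and $z'\in Z(K')$. Let $\beta,\beta'$ be the radii of the two shadows and $\theta\le\pi$ the angle between their centers. Then $\theta>\beta+\beta'$, hence
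\[
z\cdot z'=|\vec z|\,|\vec z\,'|\,(\cos\beta\cos\beta'-\cos\theta)>|\vec z|\,|\vec z\,'|\sin\beta\sin\beta'\geq0 .
\]
By compactness there is $c>0$ such that $z\cdot z'\ge c|z||z'|$ on $Z(K)\times Z(K')$.

$(i)$ For $|y|<2\rho$ we get
\[
(z-z'+y)^2\le-2c|z||z'|+4\rho(|z|+|z'|)+4\rho^2 .
\]
This is negative if $|z|$ and $|z'|$ are both large.

$(ii)$ Choose $K'$ disjoint from $K$ and with non-empty interior, and a spacelike cone $C'\subset Z(K')$. Put $C_0=x_0+C'$ with $x_0=(3\rho,\vec0)$. Fix $v\in K^*$. For $z\in Z(K)$, $z'\in C'$, $|y|<\rho$ and $q=v+x_0-y$, we have
\[
(z-q-z')^2=(z^2-2z\cdot q)+q^2+(z'^2+2z'\cdot q-2z\cdot z').
\]
The last bracket is at most $2|z'|(|q|-c|z|)$, which is negative for large $|z|$. If $z$ is lightlike, then $z\cdot q\ge\rho|z|$. Hence $z\cdot q\ge\rho|z|/2$ for $z$ in a conic neighbourhood of the lightlike elements of $Z(K)$, uniformly in $y$. Outside this neighbourhood $z^2\le-c'|z|^2$ for some $c'>0$. So the first bracket tends to $-\infty$ as $|z|\to\infty$, uniformly in $y$, while $q^2$ stays bounded.
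\end{proof}

We now define
\[
\N(K,\rho)=\bigcap_{T>0}\A(R_T(K,\rho)).
\]
For an open set $\Theta\subset\Sp$, the \emph{outgoing radiation algebra} $\N(\Theta)$ is the von Neumann algebra generated by all $\N(K,\rho)$ with $K\subset\Theta$ and $\rho>0$. If $\Theta\neq\Sp$, these algebras form a directed family. We put $\Hi(\Theta)=\overline{\N(\Theta)\Omega}$.

\begin{Prop}\label{rad}
The following hold:
\begin{itemize}
\item[$(i)$] $\N(\Theta)$ increases with $\Theta$, and $\alpha_{(\Lambda,a)}(\N(\Theta))=\N(\Lambda\Theta)$. In particular each $\N(\Theta)$ is translation invariant.
\item[$(ii)$] $\N(\Theta_1)$ and $\N(\Theta_2)$ commute if $\Theta_1\cap\Theta_2=\emptyset$.
\item[$(iii)$] $\Omega$ is cyclic for the commutant of $\bigcup_{v\in K^*}\alpha_{-v}(\N(K,\rho))$.
\end{itemize}
\end{Prop}
\begin{proof}
The transformation $(\Lambda,a)$ maps $R_T(K,\rho)$ into $R_{T'}(\Lambda K,\rho')$, where $T'=T/\|\Lambda^{-1}\|$ and $\rho'=\|\Lambda\|\rho+|a|$. This gives $(i)$. Statements $(ii)$ and $(iii)$ follow from Lemma \ref{geo}, locality and {\bf (d)}.
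\end{proof}

\begin{Thm}\label{product}
Let $\Theta_1,\dots,\Theta_m$ be pairwise disjoint open sets. Then
\[
a_1\Omega\otimes\dots\otimes a_m\Omega\longmapsto a_1\cdots a_m\Omega,\qquad a_j\in\N(\Theta_j),
\]
extends to an isometry of $\Hi(\Theta_1)\otimes\dots\otimes\Hi(\Theta_m)$ into $\Hi$.
\end{Thm}
\begin{proof}
Let $a\in\N(\Theta_1)$ and $b\in\N(\Theta_2\cup\dots\cup\Theta_m)$. By Proposition \ref{rad}, $a$ commutes with every translate of $b$. Therefore
\[
\langle a^*\Omega,U(x)b\Omega\rangle=\langle b^*\Omega,U(-x)a\Omega\rangle,\qquad x\in\R^d .
\]
The two sides are Fourier transforms of measures supported in $\overline{\cV_+}$ and in $\overline{\cV_-}$ respectively. So both measures are concentrated at the origin, and {\bf (c)} gives $\omega(ab)=\omega(a)\omega(b)$. By induction,
\[
\langle a_1\cdots a_m\Omega,b_1\cdots b_m\Omega\rangle=\omega(a_1^*b_1\cdots a_m^*b_m)=\prod_j\langle a_j\Omega,b_j\Omega\rangle
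\]
for $a_j,b_j\in\N(\Theta_j)$.
\end{proof}

We write $\xi_1\times\dots\times\xi_m$ for the image of $\xi_1\otimes\dots\otimes\xi_m$. This product does not depend on the order of the factors. It does not change if a factor $\Omega$ is omitted, or if the $\Theta_j$ are enlarged to other disjoint open sets. Moreover
\begin{equation}\label{cov}
U(g)(\xi_1\times\dots\times\xi_m)=U(g)\xi_1\times\dots\times U(g)\xi_m .
\end{equation}
Each of these properties is clear for $\xi_j\in\N(\Theta_j)\Omega$ and extends by continuity.

\section{Localization at null infinity}

Let $b$ be a self-adjoint element of the algebra of some region. Let $h\in C^\infty(\Sp)$ be real, and let $\varphi=(\vec\nabla^2)^k\varphi_0$ with $\varphi_0\in C_c^\infty(\R^d)$ real. For $T,L>0$ we define the self-adjoint operator
\begin{equation}\label{mean}
b_{T,L}=\frac1L\int_T^{T+L}\!ds\;s^{k/2}\int_\Sp dn\int dx\;h(n)\,\varphi(x)\,\alpha_{x+s\ell_n}(b),
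\end{equation}
the integrals being taken in the weak topology. With $\hat\varphi(p)=\int\varphi(x)e^{ip\cdot x}dx$, the function $\mu(p)=|\vec p|^{-k/2}\hat\varphi(p)$ is bounded and continuous, and it vanishes at $\vec p=0$. Put
\begin{equation}\label{vec}
\psi=G(P)b\Omega,\qquad G(p)=(2\pi)^{k/2}e^{i\pi k/4}\,\mu(p)\,h(\vec p/|\vec p|)\,{\bf 1}_{\{p^0=|\vec p|>0\}} .
\end{equation}
This is a vector of $\Hi_1$.

\begin{Lemma}\label{conv}
$b_{T,L}\Omega\to\psi$ as $L\to\infty$, uniformly in $T>0$.
\end{Lemma}
\begin{proof}
For $\lambda>0$ and $e\in\Sp$ let $I(\lambda,e)=\lambda^{k/2}\int_\Sp h(n)e^{-i\lambda e\cdot n}dn$. By the method of stationary phase \cite[\S7.7]{Ho}, $I$ is bounded, and as $\lambda\to\infty$
\[
I(\lambda,e)=(2\pi)^{k/2}\big(e^{i\pi k/4-i\lambda}h(e)+e^{-i\pi k/4+i\lambda}h(-e)\big)+o(1).
\]
We have $b_{T,L}\Omega=F_{T,L}(P)b\Omega$. Here $F_{T,L}(p)=0$ for $\vec p=0$, and otherwise
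\[
F_{T,L}(p)=\mu(p)\,\frac1L\int_T^{T+L}e^{isp^0}I(s|\vec p|,\vec p/|\vec p|)\,ds .
\]
These functions are uniformly bounded. The mean of $e^{is(p^0\mp|\vec p|)}$ over $[T,T+L]$ equals $1$ if $p^0=\pm|\vec p|$. Otherwise it tends to $0$ as $L\to\infty$, uniformly in $T$. The mean of the $o(1)$ term tends to $0$ in the same way. Thus $\sup_T|F_{T,L}(p)-G(p)|\to0$ for every $p\in\overline{\cV_+}$, and dominated convergence applies.
\end{proof}

\begin{Lemma}\label{dense}
Let $\Theta\subset\Sp$ be open, and let $D$ be a region such that $\Omega$ is cyclic for $\A(D)$. The vectors \eqref{vec} with $b\in\A(D)$ and $\supp h\subset\Theta$ span a dense real subspace of $\Hi_1(\Theta)$.
\end{Lemma}
\begin{proof}
Suppose that $\eta\in\Hi_1(\Theta)$ satisfies ${\rm Re}\langle\eta,\psi\rangle=0$ for all these vectors. They form a translation invariant set, so $f(x)=\langle\eta,U(x)\psi\rangle$ satisfies $f=-\bar f$. The functions $f$ and $\bar f$ are Fourier transforms of measures carried by the disjoint sets $\overline{\cV_\pm}\setminus\{0\}$. Hence $f=0$. By cyclicity, $G(P)^*\eta=0$ for all admissible $\varphi$ and $h$. Countably many of the functions $G$ have no common zero on $\{\lambda\ell_n:\lambda>0,\ n\in\Theta\}$, so $\eta=0$.
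\end{proof}

The norms of the operators \eqref{mean} are not under control. The next lemma shows that this does not matter.

\begin{Lemma}\label{decr}
Let $(\M_T)$ be a decreasing family of von Neumann algebras with intersection $\M$, and let $\Omega$ be cyclic for $\M'$. If $\psi$ lies in the closure of $(\M_T)_{\rm sa}\Omega$ for every $T$, then $\psi\in\overline{\M\Omega}$.
\end{Lemma}
\begin{proof}
For $c\in\M_T'$ and $b=b^*\in\M_T$ we have $\langle\Omega,cb\Omega\rangle=\langle b\Omega,c\Omega\rangle$. Passing to the limit,
\[
\langle\Omega,c\psi\rangle=\langle\psi,c\Omega\rangle .
\]
The union of the algebras $\M_T'$ is weakly dense in $\M'$, so this identity holds for every $c\in\M'$. The projection $Q$ onto $\overline{\M\Omega}$ lies in $\M'$. Replacing $c$ by $c(1-Q)$ gives $\langle c^*\Omega,(1-Q)\psi\rangle=0$ for all $c\in\M'$. Therefore $Q\psi=\psi$.
\end{proof}

\begin{Thm}\label{scri}
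$\Hi_1(\Theta)\subset\Hi(\Theta)$ for every open set $\Theta\subset\Sp$.
\end{Thm}
\begin{proof}
Let $n_0\in\Theta$. Choose $0<\beta<\pi/4$ such that the closed cap $K$ with center $n_0$ and radius $2\beta$ lies in $\Theta$. Let $\Theta_0$ be the concentric open cap of radius $\beta/2$. The spacelike vector $(\cos\beta,n_0)$ has as its shadow the concentric cap of radius $\beta$. So there is a spacelike cone $C$ around this vector, with apex at the origin, such that
\[
z^0>0,\qquad\Theta_0\subset\sigma(z)\subset K\qquad(z\in C).
\]

Let $z\in C$, $n\in\Theta_0$ and $s>0$. Then
\[
(z+s\ell_n)^2=z^2+2s\,z\cdot\ell_n<0,\qquad|z+s\ell_n|>s .
\]
Moreover $\sigma(z+s\ell_n)\subset\sigma(z)$, because $\ell_n\cdot\ell_{n'}\ge0$ for all $n'$. Hence $x+s\ell_n+C\subset R_T(K,\rho)$ whenever $s\ge T$ and $|x|<\rho$.

Now take $b\in\A(C)$ and $\supp h\subset\Theta_0$ in \eqref{mean}, and choose $\rho$ so that $|x|<\rho$ on $\supp\varphi$. Then $b_{T,L}\in\A(R_T(K,\rho))$ for all $T$ and $L$. By Lemma \ref{conv}, Proposition \ref{rad}\,$(iii)$ and Lemma \ref{decr}, the vector \eqref{vec} lies in $\overline{\N(K,\rho)\Omega}\subset\Hi(\Theta)$. Lemma \ref{dense} gives $\Hi_1(\Theta_0)\subset\Hi(\Theta)$. Countably many such caps $\Theta_0$ cover $\Theta$.
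\end{proof}

We turn to the converse, which is not needed for the construction of collision states. We use two known facts. Let $\M$ be a von Neumann algebra with a cyclic and separating vector $\Omega$ and modular objects $\Delta,J$. Let $u(t)=e^{itH}$ fix $\Omega$ and satisfy $u(t)\M u(t)^*\subset\M$ for $t\ge0$. If $H\le0$, then Borchers' theorem \cite{Bo} gives
\begin{equation}\label{bor}
\Delta^{is}u(t)\Delta^{-is}=u(e^{2\pi s}t),\qquad Ju(t)J=u(-t).
\end{equation}
Conversely, if \eqref{bor} holds, then $H\le0$ by \cite[Theorem 3.2]{BGL}, applied to the standard subspace $\overline{\M_{\rm sa}\Omega}$.

\begin{Thm}\label{converse}
Let $\Theta\ne\Sp$ be open. The spectrum of $P$ on $\Hi(\Theta)$ lies in the closed convex cone generated by $\{\ell_n:n\in\Theta\}$. Moreover
\[
\Hi_1=\bigcap_N\ \bigoplus_{\Theta\in\Pi_N}\big(\Hi(\Theta)\ominus\C\Omega\big).
\]
\end{Thm}
\begin{proof}
Let $K\subset\Theta$, and let $\M$ be generated by the algebras $\alpha_{-v}(\N(K,\rho))$, $v\in K^*$. Then $\alpha_{-v}(\M)\subset\M$ for $v\in K^*$. By Proposition \ref{rad}\,$(iii)$, $\Omega$ is separating for $\M$. The space $\overline{\M\Omega}$ is invariant under $U(-v)$ for $v\in\cV_+$. By positivity of the energy it is then invariant under all translations, and we restrict to it.

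By Borchers' theorem, \eqref{bor} holds for $u(t)=U(-tv)$ when $v\in\cV_+$. Since $\cV_+$ spans $\R^d$, it holds for every $v$. The converse quoted above yields $P\cdot v\ge0$ for all $v\in K^*$. So the spectrum of $P$ on $\overline{\M\Omega}$ lies in the dual cone of $K^*$, which is the closed convex cone generated by $\{\ell_n:n\in K\}$. The spaces $\N(K,\rho)\Omega$ span a dense subspace of $\Hi(\Theta)$, and the first statement follows.

The sum in the second statement is orthogonal by Theorem \ref{product}, and it contains $\Hi_1$ by Theorem \ref{scri}. A vector in the intersection is orthogonal to $\Omega$. For each $N$, its spectral support lies in the union of the closed convex cones generated by the cells of $\Pi_N$. These unions shrink to the boundary of $\cV_+$, so the vector lies in $\Hi_1$.
\end{proof}

\section{Collision states}

\begin{Thm}\label{main}
Let $\A$ be a net satisfying {\bf (a)}--{\bf (d)} on $\R^d$, $d\ge3$. There is a unique isometry $V^\out:\Gamma(\Hi_1)\to\Hi$ such that $V^\out\Omega_0=\Omega$ and
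\begin{equation}\label{wave}
V^\out a^*(\psi_1)\cdots a^*(\psi_m)\Omega_0=\psi_1\times\dots\times\psi_m
\end{equation}
whenever $\psi_j\in\Hi_1(\Theta_j)$, with $\Theta_1,\dots,\Theta_m$ open and pairwise disjoint. It is the identity on $\Hi_1$, and
\[
U(g)V^\out=V^\out\,\Gamma(U_1(g)),\qquad g\in{\mathcal P}_+^\uparrow .
\]
\end{Thm}
\begin{proof}
In $\Gamma(\Hi_1)=\bigotimes_{\Theta\in\Pi_N}\Gamma(\Hi_1(\Theta))$ consider the subspace
\[
\Gamma_N=\bigotimes_{\Theta\in\Pi_N}\big(\C\oplus\Hi_1(\Theta)\big),
\]
whose vectors have at most one particle in each cell. By Theorem \ref{scri}, $\C\Omega\oplus\Hi_1(\Theta)$ is a subspace of $\Hi(\Theta)$. So Theorem \ref{product} gives an isometry $V_N:\Gamma_N\to\Hi$, which satisfies \eqref{wave} when the $\Theta_j$ are distinct cells of $\Pi_N$.

Split each $\psi_j$ according to the cells of $\Pi_{N+1}$. This shows that $\Gamma_N\subset\Gamma_{N+1}$. It also shows that $V_{N+1}$ extends $V_N$, because the product $\times$ is multilinear and does not change when the sets are enlarged.

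The union of the spaces $\Gamma_N$ is dense. Indeed, on the $m$-particle space the projection onto $\Gamma_N^\perp$ is the spectral projection of $E^{\otimes m}$ for the set of $(n_1,\dots,n_m)$ having two entries in a common cell of $\Pi_N$. These sets decrease, and their intersection lies in the union of the diagonals $n_i=n_j$. That union is a null set for $E^{\otimes m}$ by Lemma \ref{ac}. Hence the $V_N$ have a common isometric extension $V^\out$.

Now let the $\Theta_j$ be arbitrary disjoint open sets, and let $\Theta_j^N$ be the union of the cells of $\Pi_N$ contained in $\Theta_j$. Then $E(\Theta_j^N)\psi_j\to\psi_j$. Formula \eqref{wave} holds for these approximants by multilinearity, and both of its sides are continuous in the $\psi_j$. This proves \eqref{wave}.

The vectors $a^*(\psi_1)\cdots a^*(\psi_m)\Omega_0$ in \eqref{wave}, together with $\Omega_0$, are total. This gives uniqueness and, with \eqref{cov}, the intertwining property.
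\end{proof}

The vectors \eqref{wave} are outgoing states in the following sense. Operators that create the particles separately, at late times and in different directions, create their product when applied together.

\begin{Prop}\label{asy}
Let $\Theta_1,\dots,\Theta_m$ be pairwise disjoint open proper subsets of $\Sp$, and let $K_j\subset\Theta_j$. Let $a_{j,T}\in\A(R_T(K_j,\rho))$ be bounded uniformly in $T$, and suppose that $a_{j,T}\Omega\to\xi_j$ as $T\to\infty$. Then $\xi_j\in\Hi(\Theta_j)$ and
\[
\lim_{T\to\infty}a_{1,T}\cdots a_{m,T}\Omega=\xi_1\times\dots\times\xi_m .
\]
Every $\psi_j\in\Hi_1(\Theta_j)$ is a limit of such vectors $\xi_j$, and the right-hand side then tends to $\psi_1\times\dots\times\psi_m$.
\end{Prop}
\begin{proof}
Let $M$ be a bound for the norms, and let $a_j$ be a weak limit point of $(a_{j,T})$. Then $a_j\in\N(K_j,\rho)$ and $a_j\Omega=\xi_j$. For large $T$, operators with different indices $j$ commute by Lemma \ref{geo}. A telescopic sum then gives
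\begin{equation}\label{tele}
\|a_{1,T}\cdots a_{m,T}\Omega-a_1\cdots a_m\Omega\|\le M^{m-1}\sum_j\|(a_{j,T}-a_j)\Omega\| .
\end{equation}
This proves the first statement. The second follows from Theorems \ref{scri} and \ref{product}, using constant families in the algebras $\N(K_j,\rho)$.
\end{proof}

Replacing $R_T(K,\rho)$ by $-R_T(K,\rho)$, and $s\ell_n$ by $-s\ell_n$ in \eqref{mean}, gives the incoming radiation algebras $\N^\inn(\Theta)$ and an isometry $V^\inn$. The proof of Theorem \ref{main} is the same, with the phase $e^{-i\pi k/4}$ in \eqref{vec}. The \emph{scattering matrix} is the contraction
\[
S=(V^\out)^*V^\inn .
\]
It commutes with $\Gamma(U_1)$ and is the identity on $\C\oplus\Hi_1$. It is unitary if and only if the two wave operators have the same range.

\begin{rem}
The construction extends to nets with normal Bose-Fermi commutation relations, covariant under the covering group. In Proposition \ref{rad}\,$(ii)$ the algebras graded-commute. In $(iii)$ the commutant contains the twisted algebra of $C_0$, so it is still cyclic. In Theorem \ref{product} one takes homogeneous $a$ and $b$, and a sign in the first identity does not affect the support argument. The proof of Theorem \ref{scri} is unchanged, and $\Gamma(\Hi_1)$ becomes the graded Fock space. Half-integer helicities and fermionic continuous spin representations are therefore included.
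\end{rem}

We can now relate $S$ to modular localization. Let $W=\{x:x^1>|x^0|\}$, let $r$ be the reflection that reverses $x^0$ and $x^1$, and let $\Delta,J$ be the modular objects of $(\A(W),\Omega)$. Assume the Bisognano-Wichmann relations: $\Delta^{it}$ represents the rescaled boosts preserving $W$, and
\[
JU(g)J=U(rgr),\qquad J\A(D)J=\A(rD).
\]
See \cite{GL} for the derivation of the relations for $J$ from the one for $\Delta$. Then $\Delta$ and $J$ restrict to operators $\Delta_1$ and $J_1$ on $\Hi_1$. These are the data from which \cite{BGL} builds the free net on $\Gamma(\Hi_1)$.

\begin{Cor}
Under these assumptions $JV^\out=V^\inn\Gamma(J_1)$. If $V^\out$ is onto, then $S$ is unitary and
\[
(V^\out)^*\,J\Delta^{1/2}\,V^\out=S\,\Gamma(J_1)\,\Gamma(\Delta_1)^{1/2}.
\]
\end{Cor}
\begin{proof}
Define $n\mapsto\tilde n$ by $-r\ell_n=\ell_{\tilde n}$. Then $rR_T(K,\rho)=-R_T(\tilde K,\rho)$, and so $J\N(\Theta)J=\N^\inn(\tilde\Theta)$. Hence $J$ maps the outgoing product of $\xi_1,\dots,\xi_m$ to the incoming product of $J\xi_1,\dots,J\xi_m$. Since $J\Hi_1(\Theta)=\Hi_1(\tilde\Theta)$, the first formula follows from \eqref{wave}. It shows that $V^\inn$ is onto if $V^\out$ is. The second formula then follows from the intertwining property for the boosts.
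\end{proof}

This relation was found by Schroer for massive theories \cite{Sch}; see also \cite{Mu}. It now holds for massless particles of any type. In an asymptotically complete massless theory, the real subspaces of wedges are thus determined by the one-particle data of \cite{BGL} and the scattering matrix.

\section{Asymptotic fields}\label{sec:fields}

In this section the net is locally generated. By an \emph{average} we mean a finite real linear combination $X=(X_{T,L})$ of families \eqref{mean}, with each $b$ in the algebra of a double cone. We write $\psi_X$ for the corresponding combination of the vectors \eqref{vec}. By Lemma \ref{dense}, these vectors form a dense real subspace of $\Hi_1$.

We say that $X$ is supported in $K$ if all the functions $h$ are. Then $X_{T,L}\in\A(R_T(K,\rho))$ for some $\rho$ independent of $T$ and $L$, since $s\ell_n\in Z(K)$ for $n\in K$.

The indices $T,L$ will usually be omitted. A statement holds \emph{eventually} if it holds for all $L\ge L_0$ and $T\ge T_0(L)$, and $\Lim$ denotes the corresponding limit. Thus $\Lim X\Omega=\psi_X$ by Lemma \ref{conv}. Lemma \ref{comm} in the Appendix shows that, for any three averages,
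\begin{equation}\label{small}
\Lim\big\|[X,[X',X'']]\big\|=0,\qquad\Lim\big\|\big([X,X']-\omega([X,X'])\big)\Omega\big\|=0 .
\end{equation}

\begin{Prop}\label{clt}
For averages $X$ and $Y$,
\begin{itemize}
\item[$(i)$] $\Lim\big(e^{iX}e^{iY}\Omega-e^{-i\im\langle\psi_X,\psi_Y\rangle}e^{i(X+Y)}\Omega\big)=0$;
\item[$(ii)$] $\Lim\,\omega(e^{iX})=e^{-\|\psi_X\|^2/2}$.
\end{itemize}
The convergence is uniform on bounded subsets of any finite dimensional space of averages.
\end{Prop}
\begin{proof}
Put $B=[X,Y]$, so that $\Lim\omega(B)=2i\im\langle\psi_X,\psi_Y\rangle$. By \eqref{small}, for $|t|\le1$,
\begin{equation}\label{duh}
[e^{itX},Y]=i\int_0^te^{i(t-s)X}Be^{isX}ds=it\,e^{itX}B+o(1)
\end{equation}
in norm. Likewise $[B,e^{itY}]=o(1)$.

$(i)$ The unitary $u(t)=e^{-it(X+Y)}e^{itX}e^{itY}$ satisfies
\[
u'(t)=ie^{-it(X+Y)}[e^{itX},Y]e^{itY}=-t\,u(t)B+o(1).
\]
By \eqref{small}, $u'(t)\Omega=-t\,\omega(B)u(t)\Omega+o(1)$. Hence $u(1)\Omega=e^{-\omega(B)/2}\Omega+o(1)$.

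$(ii)$ Given $\varepsilon>0$, choose $Y$ with $\|\psi_Y-i\psi_X\|<\varepsilon$. Put $\phi(t)=\omega(e^{itX})$. Eventually $Y\Omega=iX\Omega+O(\varepsilon)$, and therefore
\[
\omega([e^{itX},Y])=\langle e^{-itX}\Omega,Y\Omega\rangle-\langle Y\Omega,e^{itX}\Omega\rangle=2\phi'(t)+O(\varepsilon).
\]
By \eqref{duh} and \eqref{small}, the same quantity eventually equals $-2t\|\psi_X\|^2\phi(t)+O(\varepsilon)$. The implied constants depend only on $\|\psi_X\|$. Integrating from $\phi(0)=1$ gives $\phi(1)=e^{-\|\psi_X\|^2/2}+O(\varepsilon)$.

The expressions in \eqref{small} are multilinear, and in $(ii)$ we may choose $Y$ linearly in $X$ on a finite dimensional space. This gives the uniformity.
\end{proof}

Comparing with \eqref{weyl}, we see that $\omega(e^{it_1X_1}\cdots e^{it_mX_m})$ tends to the Fock vacuum expectation of $w(t_1\psi_{X_1})\cdots w(t_m\psi_{X_m})$, locally uniformly in the $t_j$. By Fourier transformation, the same is true if some of the factors $e^{it_jX_j}$ are replaced by $f(X_j)$ with $f\in C_c^\infty(\R)$, and the corresponding Weyl operators by $f(\Phi(\psi_{X_j}))$.

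\begin{Prop}\label{coh}
$\Lim\,e^{iY}\Omega=V^\out w(\psi_Y)\Omega_0$ for every average $Y$.
\end{Prop}
\begin{proof}
Both sides are unit vectors. So it suffices to prove that
\begin{equation}\label{test}
\Lim\,\langle V^\out\Psi,e^{iY}\Omega\rangle=\langle\Psi,w(\psi_Y)\Omega_0\rangle
\end{equation}
for $\Psi$ in a total subset of $\Gamma(\Hi_1)$. For $\Psi=\Omega_0$ this is Proposition \ref{clt}\,$(ii)$. By Lemma \ref{dense} and the proof of Theorem \ref{main}, it remains to treat
\[
\Psi=a^*(\psi_1)\cdots a^*(\psi_m)\Omega_0,\qquad\psi_j=\psi_{X_j},
\]
where the averages $X_j$ are supported in pairwise disjoint sets $K_j$.

For $M>1$ choose a real $f\in C_c^\infty(\R)$ with $f(t)=t$ for $|t|\le M$ and $|f(t)|\le\min(|t|,2M)$. Let $\gamma_j$ be the centered Gaussian law with variance $\|\psi_j\|^2$. The function $(f(t)-t)^2-t^2$ lies in $C_c^\infty(\R)$, and $\Lim\|X_j\Omega\|=\|\psi_j\|$. Hence
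\[
\Lim\|(f(X_j)-X_j)\Omega\|^2=\int(f(t)-t)^2d\gamma_j(t).
\]
The right-hand side decreases faster than any power of $M$. So, if $M$ is large, eventually
\[
\|f(X_j)\Omega-\psi_j\|\le M^{-m},\qquad j=1,\dots,m .
\]

Fix a large $L$, and let $a_j$ be a weak limit point of $f(X_j)$ as $T\to\infty$. Then $a_j\in\N(K_j,\rho)$, $\|a_j\|\le2M$ and $\|a_j\Omega-\psi_j\|\le M^{-m}$. By Theorem \ref{product},
\[
\|a_1\cdots a_m\Omega-V^\out\Psi\|=O(M^{-m}).
\]
Together with the telescopic estimate \eqref{tele}, this shows that eventually
\[
\|f(X_1)\cdots f(X_m)\Omega-V^\out\Psi\|=O(M^{-1}),
\]
with a constant independent of $M$.

On the other hand, by the observation preceding the proposition,
\[
\Lim\,\langle f(X_1)\cdots f(X_m)\Omega,e^{iY}\Omega\rangle=\langle f(\Phi(\psi_1))\cdots f(\Phi(\psi_m))\Omega_0,w(\psi_Y)\Omega_0\rangle .
\]
The $\psi_j$ are mutually orthogonal, so the first vector on the right tends to $\Psi$ as $M\to\infty$. This proves \eqref{test}.
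\end{proof}

\begin{Thm}\label{fields}
Let $\A$ be a locally generated net on $\R^d$, $d\ge3$. For every average $X$ the strong limit
\[
w^\out(\psi_X)=\Lim\,e^{iX}
\]
exists on $\Hi$. It is unitary and depends only on $\psi_X$. These unitaries satisfy the Weyl relations, and
\[
w^\out(\psi_X)V^\out=V^\out w(\psi_X).
\]
Moreover, $w^\out(\psi_X)$ commutes with $\A(y+\cV_+)$ whenever $y+\cV_-$ contains $\overline{\cO}+\supp\varphi$ for each term of $X$, where $b\in\A(\cO)$.
\end{Thm}
\begin{proof}
Let $y$ be as stated; such points always exist. Let $\cO_1\subset y+\cV_+$ be a double cone. For $x\in\overline\cO+\supp\varphi$ and $x_1\in\overline{\cO_1}$, the vector $q=x_1-x$ ranges over a compact subset of $\cV_+$. Therefore
\[
(s\ell_n-q)^2=q^2-2s\,\ell_n\cdot q<0
\]
for large $s$, uniformly in $q$ and $n$. So $X$ commutes with $\A(\cO_1)$ for large $T$. By Proposition \ref{coh},
\[
\Lim\,e^{iX}c\,\Omega=c\,V^\out w(\psi_X)\Omega_0,\qquad c\in\A(\cO_1).
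\]
We may choose $\cO_1$ so that $\A(\cO_1)\Omega$ is dense. Thus the strong limit exists, is an isometry, and commutes with $\A(y+\cV_+)$.

An operator that commutes with the algebra of some forward light cone is determined by its action on $\Omega$. Hence the limit depends only on $\psi_X$. For the same reason the Weyl relations, which hold on $\Omega$ by Proposition \ref{clt}\,$(i)$, hold on $\Hi$. They imply unitarity. They also give the intertwining relation on the vectors $w(\psi_Y)\Omega_0$, which are total.
\end{proof}

\begin{rem}
The group $t\mapsto w^\out(t\psi_X)$ is strongly continuous, and its generator extends the operator $c\Omega\mapsto c\psi_X$, $c\in\A(y+\cV_+)$. This is the formula by which asymptotic fields are introduced in \cite{Bu3}. In odd dimension a free massless wave does enter the interior of the light cone. The commutation property in Theorem \ref{fields} survives because the operators \eqref{mean} are localized by their position at null infinity, and no solution of the wave equation is used.
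\end{rem}

\appendix

\section{Commutators of averages}

\begin{Lemma}\label{comm}
Let the net be locally generated, and let $X,X',X''$ be averages. For fixed $L$, as $T\to\infty$,
\[
\big\|[X,[X',X'']]\big\|=O(T^{-k/2}),\qquad\big\|\big([X,X']-\omega([X,X'])\big)\Omega\big\|\to0 .
\]
\end{Lemma}
\begin{proof}
By linearity we may assume that each average has a single term \eqref{mean}. Put $a=\int\varphi(x)\alpha_x(b)dx$. Then
\[
X=T^{k/2}\int_\Sp\alpha_{T\ell_n}(x_T(n))\,dn,\qquad
x_T(n)=\frac{h(n)}L\int_0^L\Big(1+\frac sT\Big)^{k/2}\alpha_{s\ell_n}(a)\,ds ,
\]
and similarly for $X'$ and $X''$.

For $T\ge1$ the operators $x_T(n)$ are uniformly bounded and lie in the algebra of a fixed double cone. The vector $T(\ell_{n'}-\ell_n)$ is purely spatial, of length $T|n'-n|$. So there is $\delta>0$ such that the integrands at $n$ and $n'$ commute unless $|n-n'|\le\delta/T$. For given $n$, this confines $n'$ to a set of measure $O(T^{-k})$. The double commutator therefore has norm $O(T^{3k/2}\,T^{-2k})$.

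Let $Q$ be the projection onto $\Omega^\perp$. Then $Q[X,X']\Omega=\int_\Sp U(T\ell_n)\zeta_T(n)\,dn$, where
\[
\zeta_T(n)=T^k\int_{|n'-n|\le\delta/T}Q\big[x_T(n),\alpha_{T(\ell_{n'}-\ell_n)}(x'_T(n'))\big]\Omega\,dn' .
\]
The vectors $Q[\alpha_x(a),\alpha_{x'}(a')]\Omega$ with $|x|,|x'|\le2L+\delta$ form a compact set. Every $\zeta_T(n)$ lies in a fixed multiple of its closed absolutely convex hull, which is a compact subset of $\Omega^\perp$.

By the cluster property of the unique vacuum \cite{Haag}, $U(0,\vec x)Q\to0$ weakly as $|\vec x|\to\infty$. The convergence of matrix elements is uniform on compact sets of vectors. Hence, in
\[
\|Q[X,X']\Omega\|^2=\iint\big\langle\zeta_T(n),U(T(\ell_{n'}-\ell_n))\zeta_T(n')\big\rangle\,dn\,dn',
\]
the integrand is bounded and tends to zero for $n\ne n'$. Dominated convergence completes the proof.
\end{proof}

\end{document}
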